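\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\vac}{e_{\varnothing}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}

\title{A square-root bound for sets without square differences\\ modulo a squarefree integer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
    We prove that, for every squarefree $m$, a subset of $\ZZ_m$ in which no two distinct elements differ by a square has size at most $5^{\omega(m)}\sqrt{m} = m^{1/2 + o(1)}$, where $\omega(m)$ is the number of prime factors of $m$.
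    This establishes the exponent in a conjecture of Ruzsa (1984), who proposed the bound $\sqrt{m}$ and proved it when all prime factors of $m$ are $1$ modulo $4$.
    The earlier bound of Gabdullin has the factor $(3\omega(m))^{3\omega(m)/2}$ in place of $5^{\omega(m)}$, and is trivial when $m$ has very many prime factors.
    We also obtain the exponent $1/2$ with the squares replaced by the values of any nonconstant polynomial that has a root modulo every prime, and we give bounds for moduli that are not squarefree.
    The proof is a rank argument over a von Neumann algebra with a trace, which we construct for each prime on a twisted Fock space.
    Its only arithmetic input is square-root cancellation in complete exponential sums.
\end{abstract}

\section{Introduction}

\subsection{Square Differences in the Integers and Modulo $m$}

Let $D(N)$ be the largest size of a subset of $\{1, \dots, N\}$ in which no two distinct elements differ by a square.
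Furstenberg \cite{Fur77} and S\'ark\"ozy \cite{Sar78} showed that $D(N) = o(N)$.
A long sequence of improvements led to the bound $O(N e^{-c\sqrt{\log N}})$ of Green and Sawhney \cite{GS24}, and a recent preprint \cite{Ope26a} gives $D(N) = O(N^{1-c})$ for some $c > 0$.

The best known constructions come from modular arithmetic.
Write $r(m)$ for the largest size of a set $A \subseteq \ZZ_m$ such that $A - A$ contains no nonzero square of $\ZZ_m$.
Ruzsa \cite{Ruz84} showed that every squarefree $m > 1$ gives
\begin{equation}
    \label{eq:ruzsa-construction}
    D(N) \geq c_m N^{\gamma(m)}, \qquad \gamma(m) = \frac{1}{2} + \frac{\log r(m)}{2 \log m},
\end{equation}
with $c_m > 0$.
He used $m = 65$ to reach the exponent $0.7330\ldots$, and \cite{BG08,Lew15} used $m = 205$ to reach $0.7334\ldots$.
In the same paper Ruzsa made the following conjecture, which says that $\gamma(m)$ never exceeds $3/4$.\footnote{Krachun \cite{Kra26} has since shown that $D(N) \geq N^{0.7527}$ for large $N$. His construction is different from \eqref{eq:ruzsa-construction} and does not contradict the conjecture.}

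\begin{conjecture}[Ruzsa]
    \label{conj:ruzsa}
    For every squarefree $m$, $r(m) \leq \sqrt{m}$.
\end{conjecture}

Ruzsa proved this when every prime factor of $m$ is $1$ modulo $4$.
For general squarefree $m$, progress has been much slower.
Matolcsi and Ruzsa obtained $r(m) \leq m e^{-c\sqrt{\log m}}$ (see the accounts in \cite{Gab16,FG21}).
Gabdullin \cite{Gab16} then proved
\begin{equation}
    \label{eq:gabdullin}
    r(m) \leq \min\left\{ (3\omega(m))^{3\omega(m)/2} \sqrt{m}, \,\, m^{1 - c / \log\log m} \right\},
\end{equation}
where $\omega(m)$ is the number of distinct prime factors of $m$.
The first expression is $m^{1/2 + o(1)}$ when $\omega(m) = o(\log m / \log\log m)$, and Ford and Gabdullin \cite{FG21} refined it to go slightly below $\sqrt{m}$ for almost all $m$.
However, if $m$ is the product of the first $n$ primes, or of the first $n$ primes that are $3$ modulo $4$, then the first expression exceeds $m$.
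Since $r(m) \leq D(m)$, the result of \cite{Ope26a} gives $r(m) = O(m^{1-c})$ for some $c > 0$.
To our knowledge, this is the strongest bound in the literature that holds for all squarefree $m$.

\subsection{Paley Graphs, Paley Tournaments, and Products}

Let $\Gamma_p$ be the digraph on $\FF_p$ with an arc from $x$ to $y$ whenever $y - x$ is a square.
By the Chinese remainder theorem, for squarefree $m$ the number $r(m)$ is the independence number of the strong product of the $\Gamma_p$ over $p \mid m$.
One therefore looks for an upper bound on independence numbers that is multiplicative under products and is about $\sqrt{p}$ on $\Gamma_p$.

When $p \equiv 1 \pmod 4$, the digraph $\Gamma_p$ is the undirected Paley graph, and the $\vartheta$ function of Lov\'asz \cite{Lov79} is such a bound.
It is multiplicative because tensor products preserve positive semidefiniteness.
Positivity is also available for cubes, since $-1$ is a cube, and Matolcsi and Ruzsa \cite{MR21} used it to obtain the exponent $1/2$ in that case.
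When $p \equiv 3 \pmod 4$, on the other hand, $\Gamma_p$ is a tournament.
Its nontrivial eigenvalues are not real, and their arguments add up in a product, so positivity is lost.

The other classical multiplicative bound is the rank bound of Haemers \cite{Hae79}.
It needs no symmetry, and Alon \cite{Alo98} applied an argument of this kind to products of digraphs.
On $\Gamma_p$ that argument gives $(p+1)/2$.
This saves only a constant factor per prime, and it is the source of the second expression in \eqref{eq:gabdullin}.

\subsection{Our Contributions}

Our main result is that Conjecture~\ref{conj:ruzsa} holds up to a factor of $m^{o(1)}$.

\begin{theorem}
    \label{thm:main}
    For every squarefree $m$,
    \begin{equation}
        r(m) \leq 5^{\omega(m)} \sqrt{m}.
    \end{equation}
    In particular, $r(m) \leq m^{1/2 + O(1/\log\log m)}$ as $m \to \infty$ through squarefree integers.
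\end{theorem}

\noindent
It follows that the exponent in \eqref{eq:ruzsa-construction} satisfies $\gamma(m) \leq 3/4 + o(1)$.
We do not prove the exact inequality $r(m) \leq \sqrt{m}$, which remains open.

The main ingredient is a $p \times p$ matrix of rank $O(\sqrt{p})$ that vanishes off the arcs of $\Gamma_p$ and whose diagonal entries have rank bounded below by a constant.
Its entries lie in a von Neumann algebra with a trace.
Rank bounds over such algebras were introduced, for undirected graphs, by Gao, Gribling, and Li \cite{GGL22}.
We build the algebra using the twisted Fock spaces of Bo\.zejko and Speicher \cite{BS94}.

We complement Theorem~\ref{thm:main} in three ways.
First, we replace the squares by the values of a polynomial $h \in \ZZ[t]$.
Write $r_h(m)$ for the largest size of a set $A \subseteq \ZZ_m$ with $(A - A) \cap h(\ZZ_m) \subseteq \{0\}$.
If $h$ has no root modulo a prime $p \mid m$, then the multiples of $p$ show that $r_h(m) \geq m/p$, so we must assume that roots exist.

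\begin{theorem}
    \label{thm:polynomial}
    For every $k \geq 2$ there is a constant $C_k$ with the following property.
    Let $m$ be squarefree, and let $h \in \ZZ[t]$ have degree at most $k$.
    If the reduction of $h$ modulo each prime $p \mid m$ is a nonconstant polynomial with a root in $\FF_p$, then
    \begin{equation}
        r_h(m) \leq C_k^{\omega(m)} \sqrt{m}.
    \end{equation}
    Moreover, for every fixed nonconstant $h \in \ZZ[t]$ with a root modulo every prime, $r_h(m) \leq m^{1/2 + o(1)}$ over squarefree $m$.
\end{theorem}

\noindent
This covers all powers $t^k$ and all intersective polynomials, with an exponent that does not depend on the degree.
For comparison, \cite{Ope26b} gives a power saving depending on the degree for intersective polynomials in the integers.

Second, we treat moduli that are not squarefree.
Here $\Omega(m)$ counts the prime factors of $m$ with multiplicity.

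\begin{theorem}
    \label{thm:general}
    For all $k \geq 2$ and $m \geq 1$, we have $r_{t^k}(m) \leq C_k^{\Omega(m)} m^{1 - 1/(2k)}$.
    For squares, $r(m) \leq 5^{\Omega(m)} m^{3/4}$ for all $m$, and $r(m) \leq m^{13/14}$ for all odd $m$.
\end{theorem}

Finally, in Section~\ref{sec:optimality} we show that our construction for a single prime is optimal, among rank arguments of this type, up to a factor of $4 + o(1)$.

\section{Preliminaries and Proof Overview}

\subsection{Notations}

The letter $p$ always denotes a prime.
For odd $p$, we write $\chi$ for the Legendre symbol modulo $p$, with $\chi(0) = 0$.
We count $0$ as a square.
We write $I$ for an identity operator, $J$ for an all-ones matrix, $\|\cdot\|$ for the operator norm, and $\preceq$ for the positive semidefinite order.
Inner products are linear in the second argument.

\subsection{Problem Setup}

\subsubsection{Products of Digraphs}

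All of our digraphs are finite and have a loop at every vertex.
We write $x \to y$ if there is an arc from $x$ to $y$, and $x \not\to y$ otherwise.
The \emph{product} of digraphs on vertex sets $V_1, \dots, V_n$ has vertex set $V_1 \times \cdots \times V_n$, with $x \to y$ if and only if $x_i \to y_i$ for every $i$.

\begin{definition}[Acyclic set]
    A set $A$ of vertices is \emph{acyclic} if it can be linearly ordered so that $x \not\to y$ whenever $x, y \in A$ and $x$ comes strictly after $y$.
\end{definition}

\noindent
In particular, a set with no arcs between distinct elements is acyclic.
All of our upper bounds hold for acyclic sets.

\subsubsection{Rank in a Tracial Algebra}

A \emph{tracial algebra} $(\sM, \tau)$ is a von Neumann algebra $\sM$ together with a faithful normal state $\tau$ such that $\tau(ab) = \tau(ba)$ for all $a, b \in \sM$.
The spatial tensor product of finitely many tracial algebras, with the product state, is again a tracial algebra.
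We refer to \cite{Tak79} for this background.

For a rectangular matrix $Z$ with entries in $\sM$, the projection $\Pi_Z$ onto the closure of the range of $Z$ is a square matrix with entries in $\sM$.
We define
\begin{equation}
    \rank(Z) = (\Tr \otimes \tau)(\Pi_Z),
\end{equation}
where $\Tr$ is the unnormalized matrix trace.
For $\sM = \CC$ this is the usual rank.
In general, a single element of $\sM$ has a rank in $[0, 1]$.
The following properties are standard.

\begin{proposition}[Properties of rank]
    \label{prop:rank}
    Over tracial algebras, the following hold.
    \begin{enumerate}
        \item $\rank(Z) = \rank(Z^*)$ and $\rank(YZ) \leq \min\{\rank(Y), \rank(Z)\}$. The rank of a matrix is at most its number of rows and at most its number of columns.
        \item The rank of a block upper triangular matrix is at least the sum of the ranks of its diagonal blocks.
        \item $\rank(z_1 \otimes z_2) = \rank(z_1)\rank(z_2)$ for $z_1 \in \sM_1$ and $z_2 \in \sM_2$.
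        \item $\rank(z) \geq \tau(z^*z)^2 / \tau((z^*z)^2)$ for every nonzero $z \in \sM$.
    \end{enumerate}
\end{proposition}

\begin{proof}
    The polar decomposition gives a partial isometry $W$ over $\sM$ with $WW^* = \Pi_Z$ and $W^*W = \Pi_{Z^*}$, so these projections have the same trace.
    Together with $\Pi_{YZ} \preceq \Pi_Y \preceq I$, this gives the first claim.

    For the second claim it suffices to treat a matrix $Z$ with two diagonal blocks $Z_1$ and $Z_2$.
    Let $\Pi_1 = \Pi_{Z_1} \oplus 0$ and $\Pi_2 = 0 \oplus I$.
    Then $\Pi_1 \preceq \Pi_Z$ and $\Pi_2\Pi_1 = 0$, so $\Pi_2 Z = \Pi_2(\Pi_Z - \Pi_1)Z$.
    Hence
    \[
        \rank(Z_2) = \rank(\Pi_2 Z) \leq \rank(\Pi_Z - \Pi_1) = \rank(Z) - \rank(Z_1).
    \]

    The third claim follows from $\Pi_{z_1 \otimes z_2} = \Pi_{z_1} \otimes \Pi_{z_2}$.
    For the last, the Cauchy--Schwarz inequality gives $\tau(z^*z)^2 = \tau(\Pi_{z^*} z^* z)^2 \leq \tau(\Pi_{z^*})\,\tau((z^*z)^2)$.
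\end{proof}

\subsection{Proof Overview}

We use the following certificates, which are a directed variant of those in \cite{Hae79,GGL22}.

\begin{definition}[Tracial representation]
    A \emph{tracial representation} of a digraph on $V$ consists of a tracial algebra $(\sM, \tau)$, a finite set $S$, and elements $a_{x,s}, b_{s,y} \in \sM$ for $x, y \in V$ and $s \in S$, such that
    \begin{equation}
        K(x, y) = \sum_{s \in S} a_{x,s} b_{s,y}
    \end{equation}
    is zero whenever $x \not\to y$ and is nonzero whenever $x = y$.
    Its \emph{cost} is
    \begin{equation}
        \frac{|S|}{\min_{x \in V} \rank(K(x,x))}.
    \end{equation}
\end{definition}

\noindent
Every digraph has a \emph{trivial representation} of cost $|V|$, in which $\sM = \CC$, $S = V$, and $K$ is the identity matrix.

We will construct a representation of $\Gamma_p$ with $|S| = 2\lceil \sqrt{p} \rceil$ in which
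\begin{equation}
    \label{eq:overview}
    \tau(K(x,y)^* K(x,y)) = (1 + \chi(y - x))\,|S|.
\end{equation}
The right-hand side vanishes exactly when $x \not\to y$.
The argument has four steps.
\begin{enumerate}
    \item \textbf{Rank bound:} An acyclic set in a product of digraphs has size at most the product of the costs of representations of the factors. This reduces the problem to a single prime.

    \item \textbf{Choice of twist:} We combine the matrix $(\chi(y-x))_{x,y}$ with a triangle-free graph on $S$ to form a symmetric operator $T$ on the tensor square of a finite-dimensional space. The absence of triangles makes $T$ satisfy the braid relation. We have $T \succeq -I$ as soon as the degree of the graph on $S$ exceeds the norm $\sqrt{p}$ of the matrix.

    \item \textbf{Fock space:} The operator $T$ defines an inner product on the tensor algebra. Sums of creation and annihilation operators for this inner product generate a tracial algebra, and these sums serve as the $a_{x,s}$ and $b_{s,y}$.

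    \item \textbf{Moments:} A second moment calculation gives \eqref{eq:overview}. A fourth moment calculation shows that each $K(x,x)$ has rank at least $|S|/(2|S| + 1)$.
\end{enumerate}

\section{Proof of Theorem~\ref{thm:main}}

We state the construction for a single digraph in a form general enough to give Theorem~\ref{thm:polynomial} as well.
For Theorem~\ref{thm:main} only the case $L = 1$ is needed.

\begin{theorem}
    \label{thm:local}
    Let $\Gamma$ be a digraph on $V$, let $S$ be a finite nonempty set, and let $L \geq 1$.
    Suppose that $H \in \RR^{V \times V}$ and $B \in \RR^{S \times S}$ satisfy the following.
    \begin{enumerate}
        \item The entries of $H$ lie in $[-1, L]$, its diagonal is zero, and $H_{xy} = -1$ whenever $x \not\to y$.
        \item $B$ is the adjacency matrix of a triangle-free $\Delta$-regular simple graph on $S$, divided by $\Delta$, and $B \succeq -\frac{1}{L} I$.
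        \item $\Delta > L \|H\|$.
    \end{enumerate}
    Then $\Gamma$ has a tracial representation of cost at most $2|S| + 1$.
\end{theorem}

\subsection{The Rank Bound}

\begin{proposition}
    \label{prop:product}
    Suppose that $n$ digraphs have tracial representations of costs $\rho_1, \dots, \rho_n$.
    Then every acyclic set $A$ in their product satisfies $|A| \leq \rho_1 \cdots \rho_n$.
\end{proposition}

\begin{proof}
    Write $\sM_i$, $S_i$, $a^{(i)}$, $b^{(i)}$, and $K_i$ for the data of the $i$th representation.
    We work in the tensor product of the $\sM_i$.
    For $x, y \in A$, set
    \begin{equation}
        K(x, y) = \bigotimes_{i=1}^n K_i(x_i, y_i) = \sum_{s \in S_1 \times \cdots \times S_n} \left(\bigotimes_{i=1}^n a^{(i)}_{x_i, s_i}\right)\left(\bigotimes_{i=1}^n b^{(i)}_{s_i, y_i}\right).
    \end{equation}
    By the second expression and Proposition~\ref{prop:rank}, the $A \times A$ matrix $K$ has rank at most $\prod_i |S_i|$.
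    If $x \not\to y$, then some factor $K_i(x_i, y_i)$ vanishes.
    Thus $K$ is upper triangular when $A$ is suitably ordered, and Proposition~\ref{prop:rank} gives
    \begin{equation}
        \prod_{i=1}^n |S_i| \geq \rank(K) \geq \sum_{x \in A} \prod_{i=1}^n \rank(K_i(x_i, x_i)) \geq |A| \prod_{i=1}^n \frac{|S_i|}{\rho_i}.
    \end{equation}
    Rearranging gives the result.
\end{proof}

\subsection{The Twist}

From here through the proof of Theorem~\ref{thm:local}, and in Section~\ref{sec:fock-proofs}, we fix data as in that theorem.
Let $\widehat{V} = \{\hat{y} : y \in V\}$ be a disjoint copy of $V$, and let $U = V \sqcup \widehat{V}$.
Define a real symmetric matrix indexed by $V \sqcup \widehat{V} \sqcup S$ by
\begin{equation}
    G = \begin{bmatrix} 0 & H & 0 \\ H^{\top} & 0 & 0 \\ 0 & 0 & B \end{bmatrix}.
\end{equation}
Thus $G_{x\hat{y}} = H_{xy}$.
The diagonal of $G$ is zero, and its support is the disjoint union of a bipartite graph and a triangle-free graph.
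Therefore
\begin{equation}
    \label{eq:no-triangles}
    G_{ij} G_{jk} G_{ki} = 0 \quad \text{for all } i, j, k \in U \sqcup S.
\end{equation}

We call $U$ and $S$ the two \emph{sides}.
A \emph{letter} is an ordered pair $a = (i, j)$ whose entries lie on opposite sides, and its \emph{reverse} is $\bar{a} = (j, i)$.
Let $\sH$ be the complex Hilbert space with orthonormal basis $(e_a)$ indexed by the letters.
A \emph{word} is a basis vector $e_{a_1} \otimes \cdots \otimes e_{a_n}$ of $\sH^{\otimes n}$.
It is \emph{broken at $t$} if the second entry of $a_t$ differs from the first entry of $a_{t+1}$.
A word that is not broken anywhere is a \emph{path}, and we write it as
\begin{equation}
    [v_0, v_1, \dots, v_n] = e_{(v_0, v_1)} \otimes e_{(v_1, v_2)} \otimes \cdots \otimes e_{(v_{n-1}, v_n)}.
\end{equation}
The vertices of a path alternate between the two sides.

\begin{definition}[Twist]
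    The operator $T$ on $\sH \otimes \sH$ sends every broken word to zero, and acts on paths by
    \begin{equation}
        \label{eq:twist}
        T[i, j, k] = G_{ik} \sum_{\ell} G_{j\ell}\, [i, \ell, k],
    \end{equation}
    where $\ell$ ranges over the side containing $j$.
    For $1 \leq t \leq n - 1$, we write $T_t$ for the operator on $\sH^{\otimes n}$ that applies $T$ to the factors $t$ and $t + 1$.
\end{definition}

\noindent
On a path, $T_t$ changes only the vertex $v_t$.
If a word is broken at $t$, then $T_t$ sends it to zero, and every other $T_{t'}$ sends it to a linear combination of words that are still broken at $t$.
So a product of these operators in which each of $T_1, \dots, T_{n-1}$ occurs vanishes on all words other than paths.

\begin{proposition}
    \label{prop:twist}
    The operator $T$ is self-adjoint and satisfies $-I \preceq T \preceq L I$.
    On $\sH^{\otimes 3}$,
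    \begin{align}
        T_1T_2T_1 = T_2T_1T_2 &= 0, \label{eq:nil-braid} \\
        \|T_1T_2\| = \|T_2T_1\| &\leq \theta, \label{eq:decay}
    \end{align}
    where $\theta = L\|H\|/\Delta < 1$.
\end{proposition}

\begin{proof}
    On the span of the paths, $T$ is block diagonal with one block for each pair of endpoints $(i, k)$.
    If $i, k \in U$, the block is $G_{ik} B$.
    Since $G_{ik} \in [-1, L]$ and the eigenvalues of $B$ lie in $[-1/L, 1]$, the eigenvalues of this block lie in $[-1, L]$.
    If $i, k \in S$, the block is $B_{ik}$ times the restriction of $G$ to $U$, which has norm at most $\|H\|/\Delta < 1$.
    All blocks are real symmetric, so the first claim follows.

    It suffices to check the remaining claims on the span of the paths.
    By \eqref{eq:twist},
    \begin{equation}
        T_1T_2T_1[i, j, k, \ell] = \sum_{j', k', j''} (G_{ik}G_{jj'})(G_{j'\ell}G_{kk'})(G_{ik'}G_{j'j''})\,[i, j'', k', \ell].
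    \end{equation}
    Each coefficient contains the factor $G_{ik}G_{kk'}G_{ik'}$, which vanishes by \eqref{eq:no-triangles}.
    In the same way, each coefficient in $T_2T_1T_2[i,j,k,\ell]$ contains a factor $G_{j\ell}G_{jj'}G_{j'\ell}$.
    This proves \eqref{eq:nil-braid}.

    Both $T_1$ and $T_2$ preserve the span of the paths that start in $U$ and the span of the paths that start in $S$, and these two subspaces are orthogonal.
    On the first, the description of the blocks shows that $T_1$ has norm at most $L$ and $T_2$ has norm at most $\|H\|/\Delta$.
    On the second, these two bounds are exchanged.
    This proves \eqref{eq:decay}.
\end{proof}

\subsection{The Twisted Fock Space}

We now follow the construction of \cite{BS94}.
Let $\sigma_1, \dots, \sigma_{n-1}$ be the adjacent transpositions in the symmetric group $\mathfrak{S}_n$.
For $\pi \in \mathfrak{S}_n$ with a reduced expression $\pi = \sigma_{t_1} \cdots \sigma_{t_j}$, set $T_\pi = T_{t_1} \cdots T_{t_j}$.
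The $T_t$ satisfy the braid relations, by \eqref{eq:nil-braid} and because $T_t$ and $T_{t'}$ commute for $|t - t'| \geq 2$.
Hence $T_\pi$ does not depend on the reduced expression \cite[Theorem 3.3.1]{BB05}.
On $\sH^{\otimes n}$, define
\begin{align}
    P_n &= \sum_{\pi \in \mathfrak{S}_n} T_\pi, \\
    R_n &= I + T_1 + T_1T_2 + \cdots + T_1T_2\cdots T_{n-1}, \\
    R_n' &= I + T_{n-1} + T_{n-1}T_{n-2} + \cdots + T_{n-1}T_{n-2}\cdots T_1.
\end{align}
We write $\sH^{\otimes 0} = \CC\vac$, where $\vac$ is a unit vector, and we set $P_0 = I$.
Since $T_\pi^* = T_{\pi^{-1}}$, each $P_n$ is self-adjoint.

We need three properties of this construction.
They are analogous to results of \cite{BS94}, where $T$ is assumed to be a contraction.
Our $T$ need not be a contraction when $L > 1$, so we give direct proofs, which we defer to Section~\ref{sec:fock-proofs}.

\begin{proposition}[Positivity]
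    \label{prop:positive}
    $P_n \succeq 0$ for every $n$.
\end{proposition}

Equip $\bigoplus_{n \geq 0} \sH^{\otimes n}$ with the form for which the summands are orthogonal and $\langle \xi, \eta \rangle_T = \langle \xi, P_n \eta \rangle$ on $\sH^{\otimes n}$.
Let $\sF$ be the Hilbert space obtained by taking the quotient by the null vectors and completing, and write $\|\cdot\|_T$ for its norm.
In the next statement, $e_a^*$ denotes the linear functional $\langle e_a, \cdot\, \rangle$ on $\sH$.

\begin{proposition}[Boundedness]
    \label{prop:bounded}
    For each letter $a$, the maps $c_a \xi = e_a \otimes \xi$ and $c_a' \xi = \xi \otimes e_a$ define bounded operators on $\sF$.
    Their adjoints send $\vac$ to zero, and for $\xi \in \sH^{\otimes n}$ with $n \geq 1$ they are given by
    \begin{equation}
        \label{eq:adjoints}
        c_a^* \xi = (e_a^* \otimes I) R_n \xi, \qquad (c_a')^* \xi = (I \otimes e_a^*) R_n' \xi.
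    \end{equation}
\end{proposition}

Set $X_a = c_a + c_{\bar{a}}^*$, so that $X_a^* = X_{\bar{a}}$.
Let $\sM$ be the von Neumann algebra on $\sF$ generated by the $X_a$, and let $\tau(z) = \langle \vac, z\vac \rangle_T$ for $z \in \sM$.

\begin{proposition}[Traciality]
    \label{prop:tracial}
    $(\sM, \tau)$ is a tracial algebra.
\end{proposition}

\subsection{Moment Calculations}

Write $d = |S|$, and for $x, y \in V$ define
\begin{equation}
    K(x, y) = \sum_{s \in S} X_{(x, s)} X_{(s, \hat{y})}.
\end{equation}

\begin{proposition}
    \label{prop:second}
    For all $x, y \in V$, $\tau(K(x,y)^*K(x,y)) = (1 + H_{xy})\,d$.
\end{proposition}

\begin{proof}
    We have $X_{(s,\hat{y})}\vac = [s, \hat{y}]$.
    Since $x \neq \hat{y}$, the operator $c_{(s,x)}^*$ sends this vector to zero.
    Thus
    \begin{equation}
        K(x,y)\vac = \xi_{xy}, \quad \text{where } \xi_{xy} = \sum_{s \in S} [x, s, \hat{y}].
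    \end{equation}
    The columns of $B$ sum to $1$, so \eqref{eq:twist} gives $T\xi_{xy} = H_{xy}\xi_{xy}$.
    Since $P_2 = I + T$, we get $\|\xi_{xy}\|_T^2 = (1 + H_{xy})\,d$.
\end{proof}

\begin{proposition}
    \label{prop:fourth}
    For $x \in V$ and $z = K(x,x)$, we have $\tau((z^*z)^2) = 2d^2 + d$.
\end{proposition}

\begin{proof}
    We have $z\vac = \xi_{xx}$ and $z^* = \sum_{t \in S} X_{(\hat{x}, t)}X_{(t, x)}$.
    We will repeatedly use that $G_{x\hat{x}} = H_{xx} = 0$.
    First, this gives $R_2\xi_{xx} = \xi_{xx}$, so
    \begin{equation}
        \label{eq:three-letters}
        X_{(t,x)}\xi_{xx} = \sum_{s \in S} [t, x, s, \hat{x}] + [t, \hat{x}].
    \end{equation}
    Second, it gives $T_2[t,x,s,\hat{x}] = 0$, so
    \begin{equation}
        R_3[t,x,s,\hat{x}] = [t,x,s,\hat{x}] + B_{ts}\sum_{u \in U} G_{xu}\,[t,u,s,\hat{x}].
    \end{equation}
    No path beginning with the letter $(t, \hat{x})$ has a nonzero coefficient here, and hence $c_{(t,\hat{x})}^*[t,x,s,\hat{x}] = 0$.
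    Applying $X_{(\hat{x},t)}$ to \eqref{eq:three-letters} and summing over $t$, we obtain
    \begin{equation}
        z^*z\vac = d\,\vac + \eta + \zeta, \quad \text{where } \eta = \sum_{t \in S} [\hat{x}, t, \hat{x}] \text{ and } \zeta = \sum_{s, t \in S} [\hat{x}, t, x, s, \hat{x}].
    \end{equation}
    The three terms have different degrees and so are orthogonal.

    Since $G_{\hat{x}\hat{x}} = 0$, we have $T\eta = 0$ and $\|\eta\|_T^2 = d$.
    Since $G_{x\hat{x}} = 0$, we have $T_1\zeta = T_3\zeta = 0$.
    The vector $T_2\zeta$ is a linear combination of paths $[\hat{x}, t, u, s, \hat{x}]$ with $u \in \widehat{V}$.
    These paths are orthogonal to $\zeta$ in the standard inner product, and $T_1$ and $T_3$ send them to zero because $G_{\hat{x}u} = 0$.
    Consecutive factors in a reduced expression are distinct, so $T_\pi\zeta = 0$ for every $\pi$ of length at least two.
    Therefore $\|\zeta\|_T^2 = \langle \zeta, \zeta + T_2\zeta \rangle = d^2$.
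    Altogether, $\tau((z^*z)^2) = \|z^*z\vac\|_T^2 = d^2 + d + d^2$.
\end{proof}

\subsection{Final Steps}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
    Take $a_{x,s} = X_{(x,s)}$ and $b_{s,y} = X_{(s,\hat{y})}$.
    If $x \not\to y$, then $H_{xy} = -1$, so $K(x,y) = 0$ by Proposition~\ref{prop:second} and the faithfulness of $\tau$.
    By Propositions~\ref{prop:rank}, \ref{prop:second}, and \ref{prop:fourth},
    \begin{equation}
        \rank(K(x,x)) \geq \frac{d^2}{2d^2 + d} = \frac{d}{2d + 1}
    \end{equation}
    for every $x \in V$.
    The cost is therefore at most $2d + 1$.
\end{proof}

\begin{proposition}
    \label{prop:paley}
    For every prime $p$, the digraph $\Gamma_p$ has a tracial representation of cost at most
    \begin{equation}
        \min\left\{p, \, 4\lceil \sqrt{p} \rceil + 1\right\} \leq 5\sqrt{p}.
    \end{equation}
\end{proposition}

\begin{proof}
    The trivial representation has cost $p$, which settles the case $p = 2$.
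    For odd $p$, take $H_{xy} = \chi(y - x)$ and $L = 1$.
    This matrix is circulant, and its eigenvalues are zero and quadratic Gauss sums, so $\|H\| = \sqrt{p}$.
    Let $\Delta = \lceil \sqrt{p} \rceil > \sqrt{p}$, and take the graph on $S$ to be the complete bipartite graph with $\Delta$ vertices in each part.
    Then $B \succeq -I$, so Theorem~\ref{thm:local} gives a representation of cost at most $4\Delta + 1$.
    Finally, $p \leq 5\sqrt{p}$ for $p \leq 25$, and $4\Delta + 1 \leq 4\sqrt{p} + 5 \leq 5\sqrt{p}$ for $p > 25$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Identify $\ZZ_m$ with $\prod_{p \mid m} \FF_p$.
    An element is a square exactly when all of its coordinates are squares.
    So a set $A$ without nonzero square differences has no arcs between distinct elements in the product of the $\Gamma_p$.
    By Propositions~\ref{prop:product} and \ref{prop:paley}, $|A| \leq \prod_{p \mid m} 5\sqrt{p} = 5^{\omega(m)}\sqrt{m}$.
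    The last assertion follows from the standard bound $\omega(m) = O(\log m / \log\log m)$.
\end{proof}

\section{Proofs of Fock Space Properties}
\label{sec:fock-proofs}

\subsection{Tools from Coxeter Groups}

The shortest representatives of the right cosets of $\langle \sigma_2, \dots, \sigma_{n-1} \rangle$ in $\mathfrak{S}_n$ are the products $\sigma_1\sigma_2\cdots\sigma_j$ with $0 \leq j \leq n - 1$.
Every permutation is uniquely the product of an element of this subgroup and one of these representatives, and the lengths of the two factors add \cite[Section 2.4]{BB05}.
The same holds for $\langle \sigma_1, \dots, \sigma_{n-2} \rangle$ and the products $\sigma_{n-1}\sigma_{n-2}\cdots\sigma_{n-j}$.
As in \cite{BS94}, this gives, for $n \geq 1$,
\begin{equation}
    \label{eq:factorization}
    P_n = (I \otimes P_{n-1})R_n = (P_{n-1} \otimes I)R_n'.
\end{equation}

\subsection{Positivity}

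We use the continuity argument of \cite{BS94}, which reduces positivity to the invertibility of $R_n$.
In our setting, invertibility follows from \eqref{eq:nil-braid} without any upper bound on $T$.

\begin{proof}[Proof of Proposition~\ref{prop:positive}]
    Suppose first that $I + T$ is invertible.
    We claim that $R_n$ is then invertible for every $n \geq 2$.
    Write
    \begin{equation}
        R_n = I + T_1Q, \quad \text{where } Q = I + T_2 + T_2T_3 + \cdots + T_2\cdots T_{n-1}.
    \end{equation}
    Since $T_1$ commutes with $T_3, \dots, T_{n-1}$ and $T_1T_2T_1 = 0$, we have $T_1QT_1 = T_1^2$.
    Thus $T_1Q$ agrees with $T_1$ on the range of $T_1$.
    If $R_n\xi = 0$, then $\xi = -T_1Q\xi$ lies in that range, so $\xi = -T_1\xi$, and hence $\xi = 0$.
    This proves the claim, since $\sH^{\otimes n}$ is finite-dimensional.
    By \eqref{eq:factorization} and induction, every $P_n$ is invertible.

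    In general, for $\lambda \in [0, 1]$ let $P_n(\lambda)$ be the operator $P_n$ formed from $\lambda T$.
    The operator $\lambda T$ also satisfies \eqref{eq:nil-braid}, and $I + \lambda T \succeq (1 - \lambda)I$ by Proposition~\ref{prop:twist}.
    So the argument above shows that $P_n(\lambda)$ is invertible for $\lambda < 1$.
    The matrices $P_n(\lambda)$ are self-adjoint and continuous in $\lambda$, and $P_n(0) = I$.
    Their smallest eigenvalue therefore stays positive on $[0, 1)$, and $P_n(1) \succeq 0$.
\end{proof}

\subsection{Boundedness}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
    Group the factors in each term of $R_n$ or $R_n'$ into consecutive pairs.
    By \eqref{eq:decay} and $\|T\| \leq L$,
    \begin{equation}
        \max\{\|R_n\|, \|R_n'\|\} \leq C, \quad \text{where } C = \frac{1 + L}{1 - \theta}.
    \end{equation}
    Taking adjoints in the standard inner product and using \eqref{eq:factorization},
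    \begin{equation}
        P_n^2 = (I \otimes P_{n-1})R_nR_n^*(I \otimes P_{n-1}) \preceq C^2 (I \otimes P_{n-1})^2.
    \end{equation}
    The square root is operator monotone, so Proposition~\ref{prop:positive} gives $P_n \preceq C(I \otimes P_{n-1})$.
    Hence $\|c_a\xi\|_T^2 \leq C\|\xi\|_T^2$ in every degree.
    So $c_a$ preserves null vectors and extends to a bounded operator on $\sF$.

    The range of $c_a$ is orthogonal to $\vac$, so $c_a^*\vac = 0$.
    For $\eta \in \sH^{\otimes (n-1)}$ and $\xi \in \sH^{\otimes n}$,
    \begin{equation}
        \langle c_a\eta, \xi \rangle_T = \langle e_a \otimes \eta, (I \otimes P_{n-1})R_n\xi \rangle = \langle \eta, (e_a^* \otimes I)R_n\xi \rangle_T,
    \end{equation}
    which is the first formula in \eqref{eq:adjoints}.
    The statements for $c_a'$ follow in the same way from the second factorization in \eqref{eq:factorization}.
\end{proof}

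\subsection{Traciality}

We show that the $X_a$ commute with their right-handed counterparts.
This is the usual route to traciality in a Fock space.
The symmetry of $T$ behind it is the cyclicity condition of \cite{BS94}, called crossing symmetry in \cite{CL23}.

\begin{proof}[Proof of Proposition~\ref{prop:tracial}]
    Set $Y_b = c_b' + (c_{\bar{b}}')^*$.
    We claim that $X_aY_b = Y_bX_a$ for all letters $a = (i, j)$ and $b = (k, \ell)$.
    Left and right creation operators commute, and therefore so do their adjoints.
    It remains to prove that
    \begin{equation}
        \label{eq:commutators}
        c_{\bar{a}}^*c_b' - c_b'c_{\bar{a}}^* = (c_{\bar{b}}')^*c_a - c_a(c_{\bar{b}}')^*.
    \end{equation}
    Applied to $\vac$, both sides give $\vac$ if $b = \bar{a}$ and zero otherwise.
    Now let $\xi$ be a word of length $n \geq 1$.
    We have $R_{n+1} - R_n \otimes I = T_1 \cdots T_n$ and $R_{n+1}' - I \otimes R_n' = T_n \cdots T_1$.
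    So, by \eqref{eq:adjoints}, the two sides of \eqref{eq:commutators} send $\xi$ to
    \begin{equation}
        \label{eq:two-sides}
        (e_{\bar{a}}^* \otimes I)\,T_1 \cdots T_n(\xi \otimes e_b) \qquad \text{and} \qquad (I \otimes e_{\bar{b}}^*)\,T_n \cdots T_1(e_a \otimes \xi).
    \end{equation}
    The products $T_1 \cdots T_n$ and $T_n \cdots T_1$ vanish on broken words and preserve the two endpoints of a path.
    Thus both vectors in \eqref{eq:two-sides} are zero unless $\xi = [v_0, \dots, v_n]$ with $v_0 = j$ and $v_n = k$.
    In that case, for a sequence $u = (u_0, \dots, u_n)$ with each $u_t$ on the side opposite to $v_t$, put
    \begin{equation}
        w(u) = \prod_{t=1}^n G_{v_{t-1}u_t}\,G_{v_tu_{t-1}}.
    \end{equation}
    Applying \eqref{eq:twist} $n$ times and using the symmetry of $G$ gives
    \begin{align}
        T_1 \cdots T_n[v_0, \dots, v_n, \ell] &= \sum_{u \,:\, u_n = \ell} w(u)\,[v_0, u_0, \dots, u_n], \\
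        T_n \cdots T_1[i, v_0, \dots, v_n] &= \sum_{u \,:\, u_0 = i} w(u)\,[u_0, \dots, u_n, v_n].
    \end{align}
    Indeed, $T_t$ replaces $v_t$ by $u_{t-1}$ in the first product and replaces $v_{t-1}$ by $u_t$ in the second, and in both it contributes the $t$th factor of $w(u)$.
    Both vectors in \eqref{eq:two-sides} are therefore equal to the sum of $w(u)[u_0, \dots, u_n]$ over those $u$ with $u_0 = i$ and $u_n = \ell$.
    This proves the claim.

    It follows that every $Y_b$ commutes with all of $\sM$.
    Also $X_a\vac = Y_a\vac = e_a$ and $X_a^*\vac = Y_a^*\vac = e_{\bar{a}}$.
    Hence, for $z \in \sM$,
    \begin{equation}
        \tau(zX_a) = \langle \vac, zY_a\vac \rangle_T = \langle Y_a^*\vac, z\vac \rangle_T = \langle X_a^*\vac, z\vac \rangle_T = \tau(X_az).
    \end{equation}
    Iterating, $\tau(zz') = \tau(z'z)$ for every polynomial $z'$ in the $X_a$.
    By weak density, the same holds for every $z' \in \sM$.

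    The state $\tau$ is normal because it is a vector state.
    To see that it is faithful, note that $Y_{a_n} \cdots Y_{a_1}\vac$ equals $e_{a_1} \otimes \cdots \otimes e_{a_n}$ plus terms of lower degree, so these vectors span a dense subspace of $\sF$.
    If $\tau(z^*z) = 0$, then $z\vac = 0$.
    Since $z$ commutes with the $Y_a$, it vanishes on this dense subspace, and so $z = 0$.
\end{proof}

\section{Polynomial Differences}

The values of a polynomial of degree $k$ may fill only about a $1/k$ fraction of $\FF_p$.
A matrix $H$ of small norm that equals $-1$ off the arcs must then have entries of order $k$.
We compensate for this by using a graph on $S$ whose smallest eigenvalue is small in absolute value compared to its degree.
We need two published results.

\begin{theorem}[Alon \cite{Alo94}]
    \label{thm:alon}
    There is an absolute constant $C$ such that, for arbitrarily large $\Delta_0$, there is a finite triangle-free $\Delta_0$-regular graph all of whose adjacency eigenvalues are at least $-C\sqrt{\Delta_0}$.
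\end{theorem}

\begin{theorem}[Weil; see {\cite[Theorem 5.38]{LN97}}]
    \label{thm:weil}
    If $f \in \FF_p[t]$ has degree $k'$ with $1 \leq k' < p$, then $|\sum_{t \in \FF_p} e^{2\pi i f(t)/p}| \leq (k' - 1)\sqrt{p}$.
\end{theorem}

If $h$ has a root modulo $p$, let $\Gamma_{h,p}$ be the digraph on $\FF_p$ with $x \to y$ if and only if $y - x \in h(\FF_p)$.
The root ensures that every vertex has a loop.

\begin{proposition}
    \label{prop:polynomial-local}
    For every $k \geq 2$ there is a constant $C_k \geq \sqrt{k}$ such that, whenever $h \in \FF_p[t]$ is nonconstant, has degree at most $k$, and has a root in $\FF_p$, the digraph $\Gamma_{h,p}$ has a tracial representation of cost at most $C_k\sqrt{p}$.
\end{proposition}

\begin{proof}
    For $p \leq k$ the trivial representation suffices, so assume $p > k$.
    Let $N(v)$ be the number of $t \in \FF_p$ with $h(t) = v$, so that $0 \leq N(v) \leq k$.
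    The matrix with entries $N(y - x) - 1$ is circulant.
    Its eigenvalues are zero and the sums $\sum_t e^{2\pi i a h(t)/p}$ for $a \neq 0$, so by Theorem~\ref{thm:weil} its norm is at most $(k-1)\sqrt{p}$.
    Let $H$ be this matrix with its diagonal set to zero.
    Then $\|H\| \leq 2k\sqrt{p}$, and $H$ satisfies the first condition of Theorem~\ref{thm:local} with $L = k$.

    By Theorem~\ref{thm:alon}, we may fix a triangle-free $\Delta_0$-regular graph, depending only on $k$, whose eigenvalues are at least $-\Delta_0/k$.
    Let $n_0$ be its number of vertices and $A_0$ its adjacency matrix.
    Replace each vertex by an independent set of size
    \begin{equation}
        q = \lfloor 2k^2\sqrt{p}/\Delta_0 \rfloor + 1,
    \end{equation}
    and each edge by a complete bipartite graph.
    The resulting graph is triangle-free and regular of degree $\Delta = \Delta_0 q > 2k^2\sqrt{p} \geq L\|H\|$.
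    Its normalized adjacency matrix is $B = (A_0/\Delta_0) \otimes (J/q)$, and $J/q$ is a projection, so $B \succeq -\frac{1}{k}I$.
    Theorem~\ref{thm:local} gives a representation of cost at most $2n_0q + 1 = O_k(\sqrt{p})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polynomial}]
    By the Chinese remainder theorem, $h(\ZZ_m) = \prod_{p \mid m} h(\FF_p)$.
    So a set $A$ with $(A - A) \cap h(\ZZ_m) \subseteq \{0\}$ has no arcs between distinct elements in the product of the $\Gamma_{h,p}$.
    The first claim follows from Propositions~\ref{prop:product} and \ref{prop:polynomial-local}.
    For the second, a fixed nonconstant $h$ is constant modulo only finitely many primes.
    Using the trivial representation at these primes changes the bound by a factor depending only on $h$.
\end{proof}

\section{General Moduli}

For a prime power, we treat each base $p$ digit as a separate factor of the product.

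\begin{proof}[Proof of Theorem~\ref{thm:general}]
    Let $p^e$ be the exact power of a prime $p$ dividing $m$.
    Write residues modulo $p^e$ as $x = \sum_{j=0}^{e-1} x_jp^j$ with $0 \leq x_j < p$.
    To the digit $j$ assign the digraph $\Gamma_{t^k,p}$ if $k \mid j$ and $p \nmid k$.
    Otherwise, assign to it the digraph on $\FF_p$ whose only arcs are loops, with its trivial representation of cost $p$.

    Suppose that $x \neq y$ and that $x_j \to y_j$ for every $j$.
    Let $j$ be the least index with $x_j \neq y_j$.
    Then $k \mid j$ and $p \nmid k$, and $y - x = p^ju$, where $u \equiv y_j - x_j \pmod p$ is a nonzero $k$th power modulo $p$.
    By Hensel's lemma $u$ is a $k$th power modulo $p^e$, and hence so is $y - x$.
    Thus a subset of $\ZZ_m$ without nonzero $k$th power differences has no arcs between distinct elements in the product of these digraphs over all primes and digits.

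    Each of the $\lceil e/k \rceil$ digits with $k \mid j$ has a representation of cost at most $C_k\sqrt{p}$.
    For $p \nmid k$ this is Proposition~\ref{prop:polynomial-local}, and for $p \mid k$ it holds because $p \leq \sqrt{k}\sqrt{p}$.
    By Proposition~\ref{prop:product},
    \begin{equation}
        r_{t^k}(m) \leq \prod_{p^e \| m} C_k^{\lceil e/k \rceil} p^{\,e - \lceil e/k \rceil/2} \leq C_k^{\Omega(m)} m^{1 - 1/(2k)}.
    \end{equation}
    For $k = 2$, Proposition~\ref{prop:paley} allows us to use the constant $5$.

    For the last claim we use, at small primes, the polynomials of Alon \cite{Alo98}, which were applied to this problem in \cite{Gab16}.
    Let $p$ be odd and let $\iota: \FF_p \to \CC$ be any injection.
    Set
    \begin{equation}
        K(x, y) = \prod_{\nu \,:\, \chi(\nu) = -1} (\iota(y) - \iota(x + \nu)).
    \end{equation}
    This vanishes exactly when $x \not\to y$ in $\Gamma_p$.
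    Expanding in powers of $\iota(y)$ gives a representation over $\sM = \CC$ of cost $(p+1)/2$.
    The concave function $t^{6/7} - (t+1)/2$ is nonnegative at $t = 1$ and $t = 91$, so $(p+1)/2 \leq p^{6/7}$ for $p \leq 91$.
    For $p > 91$ we have $5\sqrt{p} \leq p^{6/7}$, because $5^{14} < 91^5$.
    So $\Gamma_p$ has a representation of cost at most $p^{6/7}$ for every odd $p$.
    For odd $m$, the product above then gives
    \begin{equation}
        r(m) \leq \prod_{p^e \| m} p^{\,e - \lceil e/2 \rceil/7} \leq m^{13/14},
    \end{equation}
    as claimed.
\end{proof}

\section{Optimality Over Tracial Representations}
\label{sec:optimality}

We close by showing that a different choice of algebra could improve Proposition~\ref{prop:paley} by at most a constant factor.

\begin{proposition}
    For every odd prime $p$, every tracial representation of $\Gamma_p$ has cost at least $\sqrt{p}$.
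\end{proposition}

\begin{proof}
    We use the standard diagonal construction for self-complementary graphs (see \cite{Lov79}).
    Let $\nu$ be a nonsquare in $\FF_p$.
    For $v \neq 0$, exactly one of $v$ and $\nu v$ is a square.
    So the set $\{(x, \nu x) : x \in \FF_p\}$ has no arcs between distinct elements in the product of two copies of $\Gamma_p$.
    If $\Gamma_p$ has a representation of cost $\rho$, then Proposition~\ref{prop:product} gives $p \leq \rho^2$.
\end{proof}

Our proof of Theorem~\ref{thm:main} does not use that the primes are distinct.
It bounds sets without nonzero square differences in any ring $R = \FF_{p_1} \times \cdots \times \FF_{p_n}$ by $5^n\sqrt{|R|}$, and the example above shows that the exponent $1/2$ is sharp for this class of rings.
For $\ZZ_m$ with $m$ squarefree, the truth is expected to be $r(m) = m^{o(1)}$ \cite{FG21}, which is out of reach of Proposition~\ref{prop:product}.

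Proposition~\ref{prop:product} also cannot give the exact inequality of Conjecture~\ref{conj:ruzsa}, because it bounds all acyclic sets.
For instance, $\{0, 1\}$ is acyclic in $\Gamma_3$ and has more than $\sqrt{3}$ elements.
It would be interesting to know whether $r(m) = O(\sqrt{m})$ for squarefree $m$.

\end{document}
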